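\documentclass[11pt,letterpaper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\dist}{\mathbf{dist}}
\newcommand{\adist}{\widetilde{\mathbf{dist}}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\cost}{\operatorname{cost}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\Split}{\textnormal{\textsc{Split}}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Decremental Approximate Shortest Paths\\ in Polylogarithmic Amortized Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the decremental $(1+\epsilon)$-approximate single-source shortest path (SSSP) problem, an undirected graph with $n$ vertices, $m$ edges and weights in $[1,W]$ loses its edges one at a time, and all distances from a fixed source must be maintained up to a factor $1+\epsilon$. The total update time $mn^{0.5+o(1)}$ of Probst Gutenberg and Wulff-Nilsen [SODA 2020] has since been lowered to $m^{1+o(1)}$. On sparse graphs, however, the known algorithms all lose more than a polylogarithmic factor, even the randomized ones.

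We give an algorithm with total update time $\tilde O(m\epsilon^{-3}\log W)$. It is correct with high probability against an adaptive adversary that sees its entire state. Randomness is used only in one static subroutine, the cut player of the cut-matching game. A known deterministic cut player yields a deterministic algorithm with total update time $m\epsilon^{-3}2^{O(\log^{2/3}n\,(\log\log n)^{1/3})}\log W$, which lowers the subpolynomial overhead of earlier deterministic algorithms.

The same construction gives a decremental all-pairs distance oracle whose stretch, amortized update time and query time are all polylogarithmic.
\end{abstract}

\section{Introduction}

Dijkstra's algorithm finds all distances from a source in near-linear time. It is natural to ask whether the same amount of time suffices to keep these distances up to date while the graph changes.

We study this question for an undirected \emph{decremental} graph $G=(V,E,w)$, that is, a graph whose only updates are edge deletions. In the $(1+\epsilon)$-approximate single-source shortest path (SSSP) problem, a source $s$ is fixed, and after each deletion we need estimates with
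\begin{equation}\label{eq:goal}
\dist_G(s,v)\le \adist(s,v)\le(1+\epsilon)\dist_G(s,v)\qquad\text{for all }v\in V.
\end{equation}
In the all-pairs shortest path (APSP) problem, any pair of vertices may be queried, and the approximation factor is called the \emph{stretch}. An \emph{oblivious} adversary fixes the deletions in advance. An \emph{adaptive} adversary may choose them after seeing earlier answers, as happens when the data structure is called by another algorithm.

We write $n$ and $m$ for the initial numbers of vertices and edges. The initial graph is simple and connected, and its weights lie in $[1,W]$ with $W\ge2$. Update times are totals over all deletions and include preprocessing. The notation $\tilde O(\cdot)$ hides only factors $\log^{O(1)}n$.

\subsection{Related work}

\paragraph{Decremental SSSP.}
Even and Shiloach \cite{ES81} maintain exact distances in unweighted graphs in time $O(mn)$. Henzinger, Krinninger and Nanongkai \cite{HKN14} obtained a $(1+\epsilon)$-approximation in time $m^{1+o(1)}\log W$ against an oblivious adversary, and \L\k{a}cki and Nazari \cite{LN22} refined their hopset approach. Bernstein and Chechik \cite{BC16} gave the first deterministic improvement over \cite{ES81}, with time $\tilde O(n^2)$. Probst Gutenberg and Wulff-Nilsen \cite{PW20} achieved deterministic time $mn^{0.5+o(1)}$ for unweighted graphs and $\epsilon\ge1/\log^{O(1)}n$. Bernstein, Probst Gutenberg and Saranurak \cite{BPS21} lowered this to $m^{1+o(1)}$; see also \cite{KMP24}.

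Most recently, Cui, Li, Miao and Wang \cite{CLMW26} obtained deterministic time $m^{1+o(1)}\epsilon^{-1}\log W$, even for directed graphs and also for insertions. They use the min-ratio cut data structure of \cite{BCK24}, and their bound contains a power of its approximation factor $2^{O(\log^{5/6}m\log\log m)}$. We know of no earlier $\tilde O(m)$ bound for general sparse graphs, even with unit weights, constant $\epsilon$ and an oblivious adversary.

\paragraph{Decremental APSP and covers.}
Polylogarithmic stretch is known in time $m^{1+o(1)}$ against an oblivious adversary \cite{Che18,LN22}. Deterministic distance oracles and neighborhood covers appear in \cite{Chu21,BPS21,KMP24,HLS24}, all with more than polylogarithmic amortized update time. Under edge \emph{insertions}, polylogarithmic stretch and update time were achieved together in \cite{FNP23}.

\paragraph{Transshipment.}
In static graphs, gradient descent turns a crude approximation for transshipment into an accurate one \cite{She17,BFKL21}. Rozho\v{n}, Grunau, Haeupler, Zuzic and Li \cite{RGH22} obtain the crude approximation from neighborhood covers. They then use the accurate solution to build the cover at the next distance scale. Our algorithm is a decremental version of this loop.

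\subsection{Our Contributions}

Our main result removes the $n^{o(1)}$ factor from decremental SSSP.

\begin{theorem}\label{thm:sssp}
Let $G$ be an undirected decremental graph with source $s$, and let $0<\epsilon\le1$. Estimates satisfying \eqref{eq:goal} can be maintained explicitly, and hence queried in constant time,
\begin{enumerate}
\item[(a)] in total time $\tilde O(m\epsilon^{-3}\log W)$ by a randomized algorithm, which succeeds with high probability even if the adversary sees its entire state before each deletion;
\item[(b)] in total time $m\epsilon^{-3}\,2^{O(\log^{2/3}n\,(\log\log n)^{1/3})}\log W$ by a deterministic algorithm.
\end{enumerate}
\end{theorem}

For the graphs and accuracies considered in \cite{PW20}, part (a) gives time $\tilde O(m)$, which is optimal up to logarithmic factors. In the same range, part (b) is faster than every deterministic bound we know of, including those of \cite{BPS21,CLMW26}. For very small $\epsilon$, the bound of \cite{CLMW26} remains better. Like the decremental algorithms of \cite{PW20,CLMW26}, ours reports distances and does not report paths.

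Both parts follow from one deterministic reduction to a static problem. A cut player with overhead $\gamma$ (Definition~\ref{def:player}) gives total time $m\epsilon^{-3}\poly(\gamma)\log W$. The reduction also yields an all-pairs oracle.

\begin{theorem}\label{thm:apsp}
There is a randomized decremental distance oracle for undirected graphs with stretch $\log^{O(1)}n$, total update time $\tilde O(m\log W)$ and query time $\tilde O(\log W)$. It succeeds with high probability against the adversary of Theorem~\ref{thm:sssp}(a).
\end{theorem}

\subsection{Overview and Techniques}

\paragraph{Levels whose losses do not multiply.}
Earlier algorithms use hierarchies in which every level multiplies the error or the number of updates. We keep one cover of $G$ by overlapping clusters for each scale $\rho=2^i$. Clusters have diameter at most $\alpha\rho$, and each cover is maintained with the help of the smaller ones. The quality $\alpha$ of the smaller covers affects the time spent on the next cover, but affects neither its quality nor how often it changes. So one value of $\alpha$ serves all scales, and the running times add up.

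\paragraph{Distances from covers.}
We minimize a convex function of vertex labels $y$. It pulls all labels up, holds the sources near zero, and penalizes label differences that exceed edge weights. As in \cite{BCK24,CLMW26}, a deletion can only lower the function. We move the labels inside a cluster only when the gain pays for visiting them. If no such move exists, we test the gradient against a vector that is exponentially large wherever $y$ is too small. This shows that every single label is accurate (Section~\ref{sec:dist}).

\paragraph{Covers from distances.}
A ball can be split off a cluster cheaply if its center is far from most of the cluster (Section~\ref{sec:cover}). To find such centers, we maintain distances from a \emph{core}, a set of small diameter that contains most of the cluster. Following \cite{BPS21}, we certify the core by an expander whose edges are embedded as short paths.

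\paragraph{Paths that survive deletions.}
We do not discard an embedded path when it loses an edge. We record the length $x$ of the part of the path on which something has changed. The smaller covers guarantee detours of total length at most $\alpha x$ around this part, so we keep the path while $x<\rho/\alpha$. A larger $\alpha$ thus forces more rebuilds without enlarging the core's diameter. To bound the number of rebuilds, we route successive embeddings within common capacities of small total cost (Section~\ref{sec:route}). This is a continuous form of the congestion balancing of \cite{BPS20,BPS21}.

\section{Background}\label{sec:background}

A \emph{stage} is the preprocessing or the processing of one deletion. We write $\dist_H(K,v)$ for the distance in $H$ from a set $K$ to $v$, and $B_H(v,r)$ for the ball of radius $r$ around $v$. A vector $x$ on the vertices is \emph{$1$-Lipschitz} if $|x_u-x_v|\le w_e$ for every edge $e=uv$. A flow $f$ \emph{routes} a demand $b$ if $b_v$ is its net outflow at each $v$, and $\cost(f)=\sum_e w_e|f_e|$. The \emph{volume} of a vertex set is the sum of its degrees. A graph has \emph{conductance} at least $\phi$ if every cut has at least $\phi$ times as many edges as the smaller of the volumes of its two sides. We charge unit cost for arithmetic on reals, including $\exp$ and $\ln$.

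Until Section~\ref{sec:together} we assume that $G$ is in \emph{normal form}: it has $n$ vertices, where $n$ exceeds a large constant, maximum degree $3$, and integer weights in $[2,n^3]$. It may be disconnected. We put
\[
\lambda=\lceil\log_2(8n)\rceil,\qquad L=4\lambda,\qquad \rho_i=2^i .
\]
Every finite distance is smaller than $\rho_L$.

\begin{definition}\label{def:player}
Let $\gamma\ge\lambda$ be an integer. A \emph{cut player with overhead $\gamma$} receives a set $X$ with $2\le|X|\le n$ and plays at most $\gamma$ rounds, in total time $O(\gamma|X|)$. In each round it names disjoint sets $A,B\subseteq X$ of equal size and receives an arbitrary perfect matching between them. At the end, the simple graph on $X$ formed by all matched pairs must be connected and have conductance at least $1/\gamma$.
\end{definition}

\begin{lemma}[\cite{KRV09,KKOV07,CGL20}]\label{lem:player}
For every constant $c$, there is a randomized cut player with overhead $\log^{O(1)}n$ that fails with probability at most $n^{-c}$. There is a deterministic cut player with overhead $2^{O(\log^{2/3}n\,(\log\log n)^{1/3})}$.
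\end{lemma}
\begin{proof}
Let $N=|X|$ be even and larger than a constant. The player of \cite{KRV09} uses $O(\log^2N)$ rounds and $\tilde O(N)$ time. With probability at least $1/2$, the union of the matchings has edge expansion $\Omega(1)$. We repeat this game $O(\log n)$ times. For any $q\ge1$, the deterministic implementation in \cite{CGL20} of the game of \cite{KKOV07} uses $O(\log N)$ rounds and time $N^{1+O(1/q)}(\log N)^{O(q^2)}$, and gives edge expansion $(\log N)^{-O(q)}$. We take $q=\lceil(\log N/\log\log N)^{1/3}\rceil$.

If $N$ is odd, we leave out one vertex and attach it in an extra round. If $N$ is constant, we match all pairs one by one. Degrees are bounded by the number of rounds, so passing to the conductance of the simple graph loses only a polylogarithmic factor.
\end{proof}

We need three more tools, all deterministic.

\begin{lemma}[Expander pruning \cite{SW19}]\label{lem:prune}
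Let a connected graph with $M$ edges and conductance at least $\phi$ undergo $k\le\phi M/10$ deletions. In total time $O(M+k\phi^{-2}\log M)$ one can maintain a growing set of \emph{pruned} vertices, of initial volume at most $8k/\phi$, such that the remaining graph on the other vertices is connected and has conductance at least $\phi/6$. In particular, any two unpruned vertices are joined by a path of $O(\phi^{-1}\log(2M))$ remaining edges.
\end{lemma}

\begin{lemma}[Flow rounding \cite{KP15,ST83}]\label{lem:round}
Given a flow $f$ on $M$ edges that routes an integral demand, one can compute in time $\tilde O(M)$ an integral acyclic flow $f'$ that routes the same demand and has $|f'_e|\le|f_e|+1$ for all $e$.
\end{lemma}

\begin{lemma}\label{lem:paths}
Let $f$ be an integral acyclic flow routing $\mathbf 1_A-\mathbf 1_B$ in an $N$-vertex subgraph of $G$, where $A\cap B=\emptyset$. One can implicitly decompose $f$ into $|A|$ paths that match $A$ to $B$, and list their endpoints and lengths. While edges are marked online, one can maintain for each path an estimate in $[x/3,x]$ of the total weight $x$ of its marked edges. The total time is $\tilde O(N)$.
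\end{lemma}

We prove Lemma~\ref{lem:paths} in Appendix~\ref{sec:appendix}.

\section{A soft graph cover}\label{sec:cover}

In our covers, each vertex divides one unit of mass among its clusters, and nearby vertices divide it similarly. Static weights of this kind are used in \cite{RGH22}.

\begin{definition}\label{def:cover}
A \emph{soft cover at scale $\rho$} is a family of clusters $C\subseteq V$ with functions $p_C:V\to[0,1]$, such that $p_C$ vanishes outside $C$, $\sum_Cp_C\equiv1$, every vertex lies in at most $\lambda$ clusters, and
\begin{equation}\label{eq:smooth}
\sum_C|p_C(u)-p_C(v)|\le w_e/\rho\qquad\text{for every edge }e=uv\text{ of }G.
\end{equation}
It is \emph{$\alpha$-tight} if $\dist_G(u,v)\le\alpha\rho$ whenever $u$ and $v$ share a cluster.
\end{definition}

If $u$ and $v$ share no cluster, the sum in \eqref{eq:smooth} equals $2$. Summing \eqref{eq:smooth} along a path therefore gives
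\begin{equation}\label{eq:share}
\dist_G(u,v)<2\rho\quad\Longrightarrow\quad u\text{ and }v\text{ share a cluster.}
\end{equation}
As weights are at least $2$, the singletons form a soft cover $\cC_0$ at scale $\rho_0=1$. It never changes. A cover at a larger scale $\rho$ starts as the single cluster $V$ and changes only by the following weighted form of ball growing \cite{AP90}. Let $k(x)$ be the number of clusters containing $x$, and set
\[
\omega(S)=\sum_{x\in S}2^{k(x)},\qquad \sigma=4\lambda^2\rho,\qquad r=8\lambda^5\rho .
\]

\paragraph{The operation $\Split(C,v)$.}
Let $B_j=B_{G[C]}(v,j\sigma)$. Use Dijkstra's algorithm to find the least $j\ge0$ with
\[
\omega(B_{j+1}\setminus B_j)\le\omega(B_j)/(2\lambda^2).
\]
If $|B_{j+1}|>|C|/2$, the call \emph{fails} and changes nothing. Otherwise, let
\[
\psi(x)=\min\bigl\{1,\max\{0,\,j+1-\dist_{G[C]}(v,x)/\sigma\}\bigr\}\qquad(x\in C).
\]
Create the cluster $B_{j+1}$ with function $\psi p_C$, remove $B_j$ from $C$, and replace $p_C$ by $(1-\psi)p_C$. The vertices of $B_{j+1}$ are \emph{touched} by this call, and those of $B_j$ are \emph{moved}. An untouched vertex keeps its clusters and its values. In either case the call takes time $\tilde O(|B_{j+1}|)$.

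\begin{lemma}\label{lem:split}
Under any sequence of deletions and calls to $\Split$, the clusters form a soft cover at scale $\rho$. Every vertex is touched at most $\lambda^2$ times, and every call has $B_{j+1}\subseteq B_{G[C]}(v,r)$.
\end{lemma}
\begin{proof}
A vertex $x$ has been touched without being moved exactly $k(x)-1$ times. The sum $\sum_{C\ni x}\log_2|C|$ starts at $\log_2n$. It grows by at most $\log_2n$ on such a touch, drops by at least $1$ when $x$ is moved, and never grows otherwise. Hence $x$ has been touched at most $\lambda k(x)$ times.

We show by induction that $\omega(V)\le4n$, which implies $k(x)\le\lambda-1$. After one more split we have $k(x)\le\lambda$, so each vertex has been moved at most $\lambda^2$ times. A split raises $\omega(V)$ by at most $1/(2\lambda^2)$ times the weight of the moved vertices, and weights never decrease. Thus $\omega(V)\le2n+\omega(V)/2$, as required.

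In a call, $\omega(B_j)\ge2(1+1/(2\lambda^2))^j$. Since $\omega(V)\le 4n$, we get $j+1\le2\lambda^3$ and $(j+1)\sigma\le r$.

Finally, the sum in \eqref{eq:smooth} is initially zero. A split of $C$ changes it only if $u,v\in C$ and one of them is touched. It then grows by at most $2|\psi(u)-\psi(v)|\le2w_e/\sigma$. This happens at most $2\lambda^2$ times, which gives \eqref{eq:smooth}.
\end{proof}

In particular, the initial sizes of all clusters ever created at one scale sum to $O(\lambda^2n)$, and all successful calls together take time $\tilde O(n)$. The same operation gives a short proof of a static fact that is essentially due to \cite{RGH22}.

\begin{lemma}\label{lem:static}
Let $H$ be a connected $N$-vertex subgraph of $G$, and let $q$ be a demand on $H$ with sum zero. In deterministic time $\tilde O(N)$ one can find a flow $g$ in $H$ routing $q$ and a $1$-Lipschitz vector $x$ on $H$ with $\cost(g)\le O(\lambda^6)\ip{q}{x}$.
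\end{lemma}
\begin{proof}
For each $0<i<L$, start with $C=V(H)$ and apply $\Split$ in $H$ at scale $\rho_i$, without the size test, until $C$ is empty. Each vertex is moved once, so the proof of Lemma~\ref{lem:split} shows that we obtain a soft cover of $H$. At scale $\rho_0$ use the singletons, and at scale $\rho_L$ use one cluster. Every cluster $P$ at scale $\rho_i$ has a spanning tree of depth at most $8\lambda^5\rho_i$ with a root $z_P$.

For intersecting clusters $P,Q$ at scales $\rho_i,\rho_{i+1}$, send $q_{PQ}=\sum_vq_vp_P(v)p_Q(v)$ units from $z_P$ to $z_Q$, along the two trees and through a common vertex. Let $q^i$ be the demand that places $\sum_vq_vp_P(v)$ at $z_P$ for each $P$ at scale $\rho_i$. The flows for index $i$ route $q^i-q^{i+1}$. Since $q^0=q$ and $q^L=0$, their sum $g$ routes $q$. It can be computed by subtree sums.

Let $x'=\sum_i\rho_i\sum_{P,Q}\operatorname{sign}(q_{PQ})\,p_Pp_Q$. Then
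$\cost(g)\le24\lambda^5\sum_i\rho_i\sum_{P,Q}|q_{PQ}|=24\lambda^5\ip{q}{x'}$.
By \eqref{eq:smooth}, the vector $x=x'/(2L)$ is $1$-Lipschitz.
\end{proof}

\section{Maintaining Distances using the Covers}\label{sec:dist}

Let $\cC_j$ denote the cover at scale $\rho_j$. We now show that tight covers give accurate distances, with $\alpha$ appearing only in the running time. We will need this inside individual clusters, so the lemma is stated for an induced subgraph.

\begin{lemma}\label{lem:dist}
Let $K\subseteq C\subseteq V$ be shrinking sets, and let $N$ be the initial size of $C$. Let $1/n\le\epsilon\le1/2$, $\alpha\ge1$ and $D>0$. Put
\[
\eta=\epsilon/(12\lambda),\qquad\Delta=\eta D,
\]
and assume $\Delta\ge1$. Let $k$ be the largest index with $\alpha\rho_k\le\Delta$, or $0$ if there is none. Suppose that $\cC_0,\dots,\cC_k$ evolve as in Section~\ref{sec:cover} and are $\alpha$-tight whenever estimates are read. Then one can deterministically maintain explicit estimates $\hat y_v$, for $v\in C$, with
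\[
\min\{D,\dist_G(K,v)\}-\epsilon D\ \le\ \hat y_v\ \le\ \dist_{G[C]}(K,v)+\epsilon D
\]
in total time $N\epsilon^{-3}\poly(\alpha\lambda)$, not counting the maintenance of the covers.
\end{lemma}

The rest of this section proves the lemma. Since $\epsilon\ge1/n$, we have
\begin{equation}\label{eq:eta}
\ln(32n/\eta)\le3\lambda=\epsilon/(4\eta).
\end{equation}

\subsection{Lazy Descent}

Let $E'$ be the set of current edges of $G[C]$ of weight at most $D$. We maintain labels $y\in\mathbb R^C$, initially zero, and output $\hat y_v=\min\{D,y_v\}$. The potential is
\[
\Phi(y)=\sum_{v\in C}U_v+\sum_{v\in K}S_v+\sum_{e\in E'}Z_e,
\]
where, for $e=uv$,
\[
U_v=\Delta\ln\bigl(1+e^{(D-y_v)/\Delta}\bigr),\qquad
S_v=\Delta e^{y_v/\Delta},\qquad
Z_e=\Delta e^{-1/\eta}\cosh\frac{y_u-y_v}{\eta w_e}.
\]
All terms are positive, so removing an edge, a vertex or a source only lowers $\Phi$. Our own steps will lower it as well. Hence $\Phi$ never exceeds its initial value, which is at most $5ND=5N\Delta/\eta$. Applying this bound to single terms and using \eqref{eq:eta} gives
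\begin{equation}\label{eq:feasible}
y_v\le\epsilon D/4\quad(v\in K),\qquad |y_u-y_v|\le(1+\epsilon/4)w_e\quad(e=uv\in E').
\end{equation}
If $\dist_{G[C]}(K,v)\le D$, summing along a shortest path proves the upper bound of Lemma~\ref{lem:dist}. Otherwise that bound holds because $\hat y_v\le D$.

\paragraph{Directions.}
A \emph{bump} is a function $\rho_jp_Pp_Q$ with $j<k$, $P\in\cC_j$ and $Q\in\cC_{j+1}$, or a function $\rho_kp_P$ with $P\in\cC_k$. A bump takes values in $[0,\Delta]$ and changes by at most $2w_e$ along an edge $e$. Let $\tau(z)=e^{-z}\max\{0,1-|z|\}$. This function takes values in $[0,1]$, is $3$-Lipschitz, and satisfies
\begin{equation}\label{eq:tau}
\sum_{\ell\in\mathbb Z}e^{-\ell}\tau(z-\ell)=e^{-z}.
\end{equation}
Each bump $\varphi$ and integer $\ell$ define a \emph{direction} $x\in\mathbb R^C$, which depends on the current labels:
\[
x_v=\varphi(v)\,\tau(y_v/\Delta-\ell).
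\]
The second factor is needed because vertices that are close in $G$ may be far apart in $G[C]$, and may then have very different labels. By \eqref{eq:feasible},
\begin{equation}\label{eq:dir}
0\le x_v\le\Delta,\qquad|x_u-x_v|\le8w_e\quad(e=uv\in E').
\end{equation}
Each vertex lies in the support of at most $\beta=2(L+1)\lambda^2$ directions.

\paragraph{The algorithm.}
Put $S_v=0$ for $v\notin K$, and define
\[
\nu_v=\Delta+S_v+\sum_{e\in E':\,v\in e}Z_e,\qquad
\nu(x)=\sum_{v\in\supp x}\nu_v,\qquad
\zeta=\frac1{300\alpha\beta},\qquad\theta=\frac{\zeta\eta^2}{200}.
\]
A direction $x$ is \emph{active} if $|\ip{\nabla\Phi(y)}{x}|>\zeta\nu(x)$. Initially and after every change, we repeat the following step until no direction is active: choose an active $x$ and replace $y$ by $y\pm\theta x$, with the sign opposite to that of $\ip{\nabla\Phi(y)}{x}$.

\begin{claim}
Every step lowers $\Phi$, and the total time is $N\epsilon^{-3}\poly(\alpha\lambda)$.
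\end{claim}
\begin{proof}
Fix $x$ at its value before the step. By \eqref{eq:dir}, no term $S_v$ or $Z_e$ more than triples along the step. Also $\partial^2U_v/\partial y_v^2\le1/(4\Delta)$. So along the step, the second derivative of $\Phi$ in direction $x$ is at most
\[
\sum_{v\in\supp x}\Bigl(\frac\Delta4+3S_v+\frac{3\cdot64}{\eta^2}\sum_{e\ni v}Z_e\Bigr)\le\frac{200\,\nu(x)}{\eta^2}.
\]
The step therefore lowers $\Phi$ by at least
\[
\Bigl(\theta\zeta-\frac{100\theta^2}{\eta^2}\Bigr)\nu(x)=\frac{\zeta^2\eta^2}{400}\,\nu(x)\ge\frac{\zeta^2\eta^3D}{400}\,|\supp x|.
\]
As $0\le\Phi\le5ND$, the supports of all steps have total size $O(N\zeta^{-2}\eta^{-3})$.

We keep the directions with nonempty support in a search tree. With each we store its support, $\ip{\nabla\Phi}{x}$ and $\nu(x)$, and we keep a list of the active ones. The contribution of a vertex $v$ to these data depends only on its clusters and its values in them, its membership in $K$, its at most three edges, and the labels of $v$ and its neighbors. A label change, a removal or a touch is thus processed in time $\poly(\lambda)$. There are $O(N)$ removals, and by Lemma~\ref{lem:split} there are at most $L\lambda^2N$ touches.
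\end{proof}

\subsection{Accuracy at Every Vertex}

Suppose that no direction is active. Define
\[
g_v=(1-\epsilon/2)\min\{D,\dist_G(K,v)\},\qquad h_v=e^{(g_v-y_v)/\Delta},\qquad M=\frac1\Delta\sum_{v\in C}\nu_vh_v .
\]
Here $g$ is defined on all of $V$, and $h$ on $C$. We estimate $\ip{\nabla\Phi}{h}$ in two ways.

\begin{claim}\label{clm:small}
$|\ip{\nabla\Phi}{h}|\le M/16$.
\end{claim}
\begin{proof}
Let $F(v)=e^{g_v/\Delta}$, and choose a vertex $z_P$ in each cluster $P$. Put $F_j=\sum_{P\in\cC_j}F(z_P)p_P$, so that $F_0=F$. Telescoping gives
\[
F=\sum_{P\in\cC_k}\frac{F(z_P)}{\rho_k}\cdot\rho_kp_P
+\sum_{j<k}\ \sum_{P\in\cC_j,\,Q\in\cC_{j+1}}\frac{F(z_P)-F(z_Q)}{\rho_j}\cdot\rho_jp_Pp_Q .
\]
We check that the coefficient of each bump has absolute value at most $6\alpha F(v)/\Delta$, for every $v$ in its support. In the second sum, $v$ is within distance $\alpha\rho_j$ of $z_P$ and within distance $2\alpha\rho_j\le\Delta$ of $z_Q$. The bound follows because $g$ is $1$-Lipschitz on $G$ and $|e^t-1|\le2|t|$ for $|t|\le1$. In the first sum, either $z_P=v$ or $\dist_G(z_P,v)\le\Delta$. So $F(z_P)\le3F(v)$, and we use $2\alpha\rho_k>\Delta$.

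Multiply this expansion by \eqref{eq:tau} with $z=y_v/\Delta$. We obtain $h=\sum_xc_xx$, a combination of directions. On the support of a direction with index $\ell$ we have $e^{-\ell}\le e^{1-y_v/\Delta}$. Hence $|c_x|\le17\alpha h_v/\Delta$ for all $v\in\supp x$. Since no direction is active,
\[
|\ip{\nabla\Phi}{h}|\le\zeta\sum_x\sum_{v\in\supp x}|c_x|\nu_v\le17\alpha\beta\zeta M\le M/16.\qedhere
\]
\end{proof}

\begin{claim}\label{clm:large}
$-\ip{\nabla\Phi}{h}\ge M/8-2N$.
\end{claim}
\begin{proof}
We bound the contribution of each term of $\Phi$ to $-\ip{\nabla\Phi}{h}$. The term $U_v$ contributes at least $(h_v-1)/2$. Indeed, its derivative is always negative and is at most $-1/2$ when $y_v\le D$, while $h_v\le1$ when $y_v>D$. For $v\in K$ we have $g_v=0$, so $S_v$ contributes $-S_vh_v/\Delta=-1$.

Let $e=uv\in E'$, with $t=y_u-y_v\ge0$. The term $Z_e$ contributes
\[
I_e=\frac{Z_e}{\eta w_e}\tanh\Bigl(\frac t{\eta w_e}\Bigr)(h_v-h_u),
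\qquad\text{and we have}\qquad
\frac{h_u}{h_v}\le\exp\frac{(1-\epsilon/2)w_e-t}{\Delta}.
\]
Suppose first that $t\ge(1-\epsilon/4)w_e$. Then the hyperbolic tangent is at least $1/2$, and $h_u/h_v\le e^{-\epsilon w_e/(4\Delta)}\le e^{-w_e/D}$. As $w_e\le D$, this gives $h_v-h_u\ge h_vw_e/(2D)$. Therefore
\[
I_e\ge\frac{Z_eh_v}{4\Delta}\ge\frac{Z_e(h_u+h_v)}{8\Delta}.
\]
Otherwise $Z_e\le\Delta e^{-\epsilon/(4\eta)}\le\Delta\eta/32$ by \eqref{eq:eta}. Moreover $h_u-h_v\le h_uw_e/\Delta$, so $I_e\ge-h_u/32$. In both cases,
\[
I_e\ge\frac{Z_e(h_u+h_v)}{8\Delta}-\frac{h_u+h_v}{16}.
\]
Since degrees are at most $3$, summing all contributions yields
\[
-\ip{\nabla\Phi}{h}\ge\Bigl(\frac12-\frac3{16}\Bigr)\sum_vh_v+\sum_{e=uv}\frac{Z_e(h_u+h_v)}{8\Delta}-\frac{3N}2\ge\frac{M-|K|}8-\frac{3N}2\ge\frac M8-2N.\qedhere
\]
\end{proof}

The two claims give $M\le32N$. Since $\nu_v\ge\Delta$, every $v\in C$ has $h_v\le32N$. By \eqref{eq:eta},
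\[
y_v\ge g_v-\Delta\ln(32N)\ge\min\{D,\dist_G(K,v)\}-\epsilon D .
\]
The right side is at most $D$, so it also bounds $\hat y_v$ from below. This proves Lemma~\ref{lem:dist}.

\section{Routing within Common Capacities}\label{sec:route}

We next construct the matchings for the cut player. One matching of $N$ terminals in a graph of radius $O(r)$ can be routed at cost $O(rN)$. We show that $T$ matchings, requested online in a shrinking graph, can each be routed within the same capacities of cost $O(\lambda rN)$. It is essential that this bound does not depend on $T$.

\begin{lemma}\label{lem:route}
Let $T\ge2$ and $1\le r\le8\lambda^5\rho_L$. Suppose that at most $T$ requests arrive online. Request $t$ consists of a subgraph $H_t$ of the initial graph $G$, a set $X_t\subseteq V(H_t)$, and disjoint sets $A_t,B_t\subseteq X_t$ of equal size. With $N=|X_1|$, assume that
\begin{enumerate}
\item $H_1\supseteq H_2\supseteq\cdots$ and $X_1\supseteq X_2\supseteq\cdots$;
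\item $|V(H_1)|\le2N$ and $|X_t|\ge(1-1/T)N$;
\item some $c_t\in X_t$ has $\dist_{H_t}(c_t,v)\le2r$ for all $v\in X_t$.
\end{enumerate}
In deterministic time $N\poly(T\lambda)$ per request, one can find integral acyclic flows $f^t$ in $H_t$ routing $b^t=\mathbf 1_{A_t}-\mathbf 1_{B_t}$ such that
\[
\sum_ew_e\max_t|f^t_e|\le a_1\lambda rN ,
\]
where $a_1$ is an absolute constant.
\end{lemma}
\begin{proof}
Discard the edges heavier than $2r$, and restrict each $H_t$ to the component containing $X_t$. The assumptions still hold. Put $\delta=1/T$. We keep capacities $\kappa$ on $E(H_1)$, initially all $1$, and write $M(\kappa)=\sum_ew_e\kappa_e$. Initially $M(\kappa)\le6rN$.

During request $t$, a vector $y$ on $V(H_t)$ defines slopes $z_e=(y_u-y_v)/w_e$ and capacities
\[
\kappa_e(y)=\kappa_e\exp\sqrt{z_e^2+\delta^2}\qquad(e=uv\in E(H_t)).
\]
Other edges have $\kappa_e(y)=\kappa_e$. Let $\Psi_t(y)=M(\kappa(y))-\ip{b^t}{y}$. We will choose a vector $y^t$ with $\Psi_t(y^t)\le\Psi_t(0)$ and then replace $\kappa$ by $\kappa(y^t)$.

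\emph{The capacities stay cheap.} Consider any such choices $y^1,\dots,y^t$, and let $M_j$ be the value of $M(\kappa)$ after request $j$. Then $M_j\le e^\delta M_{j-1}+\ip{b^j}{y^j}$. Since $t\delta\le1$ and each $b^j$ has sum zero,
\[
M_t\le3\Bigl(6rN+\sum_{j\le t}\sum_{v\in X_j}|y^j_v-y^j_{c_t}|\Bigr).
\]
For each edge $e$, the absolute slopes of $e$ over all requests in which it was present sum to at most $\ln\kappa_e\le\ln M_t$. A vertex $v\in X_t$ has a path to $c_t$ of length at most $2r$ that lies in every $H_j$. So it contributes at most $2r\ln M_t$ to the double sum in total. A vertex $v\in X_j\setminus X_t$ is within distance $4r$ of $c_t$ in $H_j$, so it contributes at most $4r\ln M_t$ for this $j$. There are at most $T\cdot\delta N=N$ such pairs $(j,v)$. The double sum is therefore at most $6rN\ln M_t$, and $M_t\le18rN(1+\ln M_t)$. Hence
\begin{equation}\label{eq:cheap}
M_t=O(\lambda rN)\qquad\text{and}\qquad|\Psi_t(y^t)|=O(\lambda rN),
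\end{equation}
with absolute constants.

\emph{Finding the flow.} Start with $y=0$. Given $y$, let $f_e=\kappa_e(y)z_e/\sqrt{z_e^2+\delta^2}$ be the flow from $u$ to $v$ on $e=uv\in E(H_t)$. Then $|f_e|\le\kappa_e(y)$, and $f$ routes $b^t-q$, where $q=-\nabla\Psi_t(y)$. Apply Lemma~\ref{lem:static} to $q$, obtaining $g$ and $x$.

Suppose that $\cost(g)>\delta rN$. Then $\ip qx=\Omega(\delta rN/\lambda^6)$. The second derivative of $z\mapsto\exp\sqrt{z^2+\delta^2}$ is at most $1+1/\delta$ times the function itself. As $x$ is $1$-Lipschitz, for $0\le\theta\le1$ we get
\[
\Psi_t(y+\theta x)\le\Psi_t(y)-\theta\ip qx+O\bigl(\theta^2M(\kappa(y))/\delta\bigr).
\]
The bounds \eqref{eq:cheap} apply to every $y$ with $\Psi_t(y)\le\Psi_t(0)$. So a step with $\theta$ a small constant times $\delta^2/\lambda^7$ lowers $\Psi_t$ by $rN/\poly(T\lambda)$. We take this step and repeat. By \eqref{eq:cheap}, after $\poly(T\lambda)$ steps we have $\cost(g)\le\delta rN$.

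We then set $y^t=y$ and $g^t=g$, and round $f+g$ to $f^t$ by Lemma~\ref{lem:round}. Capacities are at least $1$ and never decrease. Thus the final capacities satisfy $\max_t|f^t_e|\le2\kappa_e+\sum_t|g^t_e|$. The weighted sum of the right side is at most $2M(\kappa)+T\delta rN=O(\lambda rN)$.
\end{proof}

\section{Keeping the Covers Tight}\label{sec:tight}

\begin{theorem}\label{thm:covers}
Given a cut player with overhead $\gamma$, there is $\alpha=O(\gamma^3\lambda^7)$ such that covers $\cC_0,\dots,\cC_L$, evolving as in Section~\ref{sec:cover} and $\alpha$-tight at the end of every stage, can be maintained in total time $n\poly(\gamma)$. Apart from the cut player, the algorithm is deterministic.
\end{theorem}

We set
\[
\alpha=a_2\gamma^3\lambda^7,\qquad J=a_3\alpha\gamma^2\lambda^9,\qquad T=\gamma J,
\]
where $a_2$ and $a_3$ are sufficiently large integer constants. The constants hidden in the two claims below depend on neither of them.

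In each stage we update the covers in order of increasing scale. Fix $i\ge1$, and write $\rho=\rho_i$ and $r=8\lambda^5\rho$. By induction on $i$, the covers $\cC_0,\dots,\cC_{i-1}$ are $\alpha$-tight for the current graph whenever we work on $\cC_i$.

\subsection{Monitoring a Cluster}

Each cluster $C\in\cC_i$ is monitored from the stage in which it is created, for as long as $|C|\ge2$. Its life is divided into \emph{phases}, and consecutive phases are grouped into \emph{epochs}.

\paragraph{Starting a phase.}
\begin{enumerate}
\item Call $\Split(C,v)$ on arbitrary vertices until a call fails, say at $c$. Let $H$ be a copy of $G[C]$ at this moment. By Lemma~\ref{lem:split}, $B_H(c,r)$ contains more than half of $C$. Next call $\Split(C,v)$ for each $v$ that has $\dist_H(c,v)>2r$ and is still in $C$. These calls touch no vertex of $B_H(c,r)$, so they all succeed. Let $X$ be the resulting set $C$. Then $c\in X$, $|X|>|V(H)|/2$ and $X\subseteq B_H(c,2r)$.

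\item Let $N$ be the size of $X$ in the first phase of the current epoch. If there is no epoch yet, or if $|X|<(1-1/T)N$, begin a new epoch with $N=|X|$ and a new instance of Lemma~\ref{lem:route}.

\item Run the cut player on $X$. Answer each round $(A,B)$ by passing $(H,X,A,B)$ to Lemma~\ref{lem:route} and decomposing the flow by Lemma~\ref{lem:paths}. This gives a graph $\Gamma$ on $X$ with conductance at least $1/\gamma$. For each edge of $\Gamma$ we keep one path in $H$ between its endpoints.

\item Call a path \emph{long} if its length exceeds $\ell=80a_1\gamma^2\lambda r$. Start Lemma~\ref{lem:prune} on $\Gamma$ and delete the edges whose paths are long. The \emph{core} $K$ is the set of unpruned vertices. Start Lemma~\ref{lem:dist} on $K\subseteq C$ with $D=4r$ and $\epsilon=1/4$.
\end{enumerate}

The first $J$ phases of an epoch make at most $T$ requests, and these satisfy the assumptions of Lemma~\ref{lem:route}. Claim~\ref{clm:phases} will show that an epoch has no further phases. The paths of a phase have total length at most $\gamma a_1\lambda rN\le2a_1\gamma\lambda r|X|$, so at most $|X|/(40\gamma)$ of them are long. In step 4 we have $1\le\Delta=r/(12\lambda)<\alpha\rho$, so Lemma~\ref{lem:dist} uses only covers below $\cC_i$.

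\paragraph{During a phase.}
A vertex of $H$ is \emph{dirty} if it has been touched in one of $\cC_1,\dots,\cC_{i-1}$ since the phase began. An edge of $H$ is \emph{dirty} if it has been deleted from $G$ or has a dirty endpoint. We mark dirty edges in the structures of Lemma~\ref{lem:paths}. A path \emph{breaks} when one of its endpoints becomes dirty or its estimate reaches $\rho/(3\alpha)$. We then delete its edge from $\Gamma$ and update $K$. If the total number of deletions from $\Gamma$ would exceed $|X|/(20\gamma)$, the phase \emph{ends} and we start a new one.

After starting a phase, and after processing the changes of a stage, we run the following loop: while some $v\in C$ has $\hat y_v>2r$, call $\Split(C,v)$ and update the estimates.

These operations are valid. The graph $\Gamma$ has at least $|X|/2$ edges, so Lemma~\ref{lem:prune} applies, and it prunes at most $8|X|/20$ vertices. Hence $|K|>|X|/2\ge|C|/2$. If $\hat y_v>2r$, then $\dist_{G[C]}(K,v)>r$ by Lemma~\ref{lem:dist}. The call $\Split(C,v)$ therefore avoids $K$, so it succeeds and preserves $K\subseteq C$.

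\subsection{Diameter and Running Time}

\begin{claim}\label{clm:diam}
When the loop stops, $\dist_G(u,v)\le\alpha\rho$ for all $u,v\in C$.
\end{claim}
\begin{proof}
Consider a path that is neither long nor broken. Its dirty edges have total weight less than $\rho/\alpha$. Take a maximal run of consecutive dirty edges, with length $x$ and ends $u'$ and $v'$. Each end is an endpoint of the path or lies on an edge that is not dirty. So neither end is dirty.

Choose $j$ with $\rho_j\le x<2\rho_j$. Then $1\le j<i$. By \eqref{eq:share}, $u'$ and $v'$ shared a cluster of $\cC_j$ when the phase began. Neither has been touched since, so they still share it. As $\cC_j$ is $\alpha$-tight, in the current graph we have $\dist_G(u',v')\le\alpha\rho_j\le\alpha x$.

Replacing every run by such a detour shows that the endpoints of the path are now at distance at most $\ell+\rho$. By Lemma~\ref{lem:prune}, any two vertices of $K$ are therefore at distance $O(\gamma\lambda)(\ell+\rho)$. Every $v\in C$ has $\hat y_v\le2r$, so Lemma~\ref{lem:dist} gives $\dist_G(K,v)\le3r$. Any two vertices of $C$ are thus at distance at most
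\[
O(\gamma\lambda)(\ell+\rho)+6r=O(\gamma^3\lambda^7)\rho .
\]
This bound does not involve $\alpha$, and it is at most $\alpha\rho$ for large $a_2$.
\end{proof}

\begin{claim}\label{clm:phases}
An epoch has at most $J$ phases.
\end{claim}
\begin{proof}
Suppose that the first $J$ phases of an epoch all end. In each of them more than $|X|/(40\gamma)\ge N/(80\gamma)$ paths break. We now bound the total number of broken paths from above.

By Lemma~\ref{lem:split}, a vertex is dirty in at most $L\lambda^2=O(\lambda^3)$ phases. An edge is deleted only once, so it too is dirty in $O(\lambda^3)$ phases. Each of the $N$ terminals is an endpoint of at most $\gamma$ paths per phase. Hence $O(\gamma\lambda^3N)$ paths break because of a dirty endpoint.

Every other broken path has dirty edges of weight at least $\rho/(3\alpha)$. In one phase, an edge $e$ lies on at most $\gamma\max_t|f^t_e|$ paths. By Lemma~\ref{lem:route}, the dirty weight summed over all paths of all $J$ phases is at most
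\[
O(\gamma\lambda^3)\sum_ew_e\max_t|f^t_e|=O(\gamma\lambda^4rN)=O(\gamma\lambda^9\rho N).
\]
In total, $O(\alpha\gamma\lambda^9N)$ paths break. This gives $J=O(\alpha\gamma^2\lambda^9)$, a contradiction for large $a_3$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:covers}]
Claim~\ref{clm:diam} shows that $\cC_i$ is $\alpha$-tight, which completes the induction on $i$.

From one epoch to the next, $N$ shrinks by a factor $1-1/T$. A cluster therefore has $O(T\lambda)$ epochs, and by Claim~\ref{clm:phases} it has $\poly(\gamma)$ phases. Each phase registers at the vertices of its graph $H$ and is notified only of deletions and touches at these vertices. It receives $O(\lambda^3|V(H)|)$ notifications, and it needs no work in a stage without one. Apart from successful splits, a phase costs $|V(H)|\poly(\gamma)$, by Definition~\ref{def:player} and Lemmas~\ref{lem:prune}, \ref{lem:paths}, \ref{lem:dist} and~\ref{lem:route}.

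The initial sizes of the clusters of $\cC_i$ sum to $O(\lambda^2n)$, and successful splits take time $\tilde O(n)$. Each of the $L$ scales thus costs $n\poly(\gamma)$.
\end{proof}

\section{Putting it all together}\label{sec:together}

We return to a general input graph. We may assume that $\epsilon\le1/8$, that $m$ exceeds a large constant, and that $1/\epsilon$ and $\log W$ are at most $m$. If one of the latter conditions fails, we can afford to run Dijkstra's algorithm after every deletion.

\paragraph{Normal form.}
Replace each vertex by a path of zero-weight edges with one node per incident edge, and identify the vertex with one of these nodes. This preserves distances and gives $n'=2m$ nodes of degree at most $3$. For each power of two $R\in[1,2nW]$, let $\mu_R=\epsilon R/n'$. Form $G_R$ by discarding the edges heavier than $R$ and replacing every other weight $w$ by $\lceil w/\mu_R\rceil+2$. Then $G_R$ is in normal form, with $n'$ in place of $n$, and
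\begin{equation}\label{eq:scale}
\dist_G(u,v)\le\mu_R\,\dist_{G_R}(u,v)\le\dist_G(u,v)+3\epsilon R .
\end{equation}
The first inequality always holds, and the second holds when $\dist_G(u,v)\le R$. We apply Theorem~\ref{thm:covers} to each of these $O(\log(nW))$ graphs.

\begin{proof}[Proof of Theorem~\ref{thm:sssp}]
In each $G_R$, run Lemma~\ref{lem:dist} with $C=V(G_R)$, $K=\{s\}$ and $D=2R/\mu_R$. Here $\Delta=n'/(6\lambda)\in[1,\rho_L]$, so the required covers are available. If $\hat y_v+\epsilon D<D$, scale $R$ \emph{proposes} the value $\mu_R(\hat y_v+\epsilon D)$ for $v$. For $v\ne s$, let $\adist(s,v)$ be the smallest proposal, or $\infty$ if there is none. We maintain it with one heap per vertex.

If $R$ makes a proposal, then $\dist_{G_R}(s,v)\le\hat y_v+\epsilon D$ by Lemma~\ref{lem:dist}. By \eqref{eq:scale}, no proposal is smaller than $\dist_G(s,v)$. If this distance is finite, choose $R$ with $R/2<\dist_G(s,v)\le R$. Then
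\[
\mu_R(\hat y_v+\epsilon D)\le\dist_G(s,v)+7\epsilon R<2R=\mu_RD .
\]
So $R$ makes a proposal, and it is at most $(1+14\epsilon)\dist_G(s,v)$. Rescaling $\epsilon$ gives \eqref{eq:goal}.

The total time is $m\epsilon^{-3}\poly(\gamma)\log W$, and the two players of Lemma~\ref{lem:player} give the two bounds. For part (a), every game is played within a single stage and uses fresh random bits. Conditioned on the entire past, it fails with probability at most $(n')^{-c}$. Only polynomially many games are played up to the first failure. A union bound shows that, with high probability, none fails.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:apsp}]
Maintain the covers of all $G_R$ with $\epsilon=1/8$ and the randomized cut player. Given $u\ne v$, return the least value $\mu_R\alpha\rho_i$ such that $u$ and $v$ share a cluster at scale $\rho_i$ in $G_R$, or $\infty$ if there is none. This takes time $\tilde O(\log W)$. By tightness and \eqref{eq:scale}, the answer is at least $\dist_G(u,v)$. If this distance is finite, choose $R$ with $R/2<\dist_G(u,v)\le R$ and $i$ with $\rho_i\le\dist_{G_R}(u,v)<2\rho_i$. By \eqref{eq:share} and \eqref{eq:scale}, the answer is at most $2\alpha\,\dist_G(u,v)$.
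\end{proof}

\section{Conclusion}

We have shown that $(1+\epsilon)$-approximate distances from a source in an undirected graph can be maintained under deletions with polylogarithmic overhead, against an adaptive adversary. The exponent of the logarithm is large, and we have not tried to reduce it.

The ideal result would be a deterministic algorithm with total time $\tilde O(m\epsilon^{-1}\log W)$ that also reports paths, and we fall short of it in three ways. First, our polylogarithmic bound is randomized. Any deterministic cut player with polylogarithmic overhead would make it deterministic, so this part of the problem reduces to a static question. Second, our dependence on $1/\epsilon$ is cubic. Third, Claim~\ref{clm:diam} shows that short paths through the pruned expander exist, but does not find them. It also remains open whether the overhead can be made polylogarithmic for insertions or for directed graphs.

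\appendix

\section{Proof of Lemma~\ref{lem:paths}}\label{sec:appendix}

We repeatedly concatenate pairs of arcs, as in the parallel flow decomposition of \cite{AKL24}. A topological order makes the schedule deterministic.

\begin{proof}
Orient each edge that carries flow in the direction of its flow, and number the vertices in topological order with $\lambda$-bit integers. The \emph{rank} of an arc is the position, in $\{0,\dots,\lambda-1\}$, of the most significant bit in which its endpoints differ. This bit is $0$ at the tail and $1$ at the head. For each $b\in B$, add an arc of weight zero and rank $\lambda$ that carries one unit from $b$ to a new vertex $b'$. Every original vertex now has at least as much outflow as inflow.

For $j=0,\dots,\lambda-1$, round $j$ eliminates the arcs of rank $j$. Let $a=(u,v)$ be such an arc. Bit $j$ of $v$ is $1$, and smaller ranks have been eliminated, so every arc leaving $v$ has rank greater than $j$. Choose one such arc $a'$. Subtract the smaller of the two flow values from both $a$ and $a'$, and put it on a new arc that represents their concatenation. Discard arcs with no flow. This preserves the demand, and the new arc has the rank of $a'$.

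The new arc is not used again in round $j$: its rank is larger than $j$, and no arc of rank $j$ enters its tail $u$. Each concatenation exhausts an arc, so the number of arcs with flow never grows. Hence each round creates $O(N)$ arcs, and concatenations are nested to depth at most $\lambda$.

After the last round, every arc carries one unit from a vertex of $A$ to some $b'$. These arcs give the matching, and expanding them gives the paths. The length of a concatenation is the sum of the lengths of its two parts.

Every arc ever created stores an estimate of its marked weight. For original arcs the estimate is exact. A concatenation resets its estimate to the sum of the estimates of its two parts whenever that sum exceeds $1+1/\lambda$ times its current estimate. By induction on the depth, estimates never exceed the true values, and are smaller by a factor of at most $(1+1/\lambda)^\lambda<3$. A nonzero estimate lies in $[2,n^4]$, so each estimate changes $O(\lambda^2)$ times. Each of the $O(\lambda N)$ concatenations is examined only when one of its two parts changes. The total time is $O(\lambda^3N)$.
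\end{proof}

\end{document}
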